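# Ramification bounds & fundamental groups of proper rigid spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The étale fundamental group of a connected proper rigid-analytic space over $\mathbf C_p$ is expected to be topologically finitely generated. We prove this up to a pro-$p$ subgroup: the group is generated by a Sylow pro-$p$ subgroup and finitely many further elements. We make no assumption on the reduction of the space and impose no bound on wild ramification. The geometric input is a Harnack inequality for the depth of a local system, which bounds Swan conductors along suitable curves linearly in the rank. It also gives a linear bound for $\mathrm H^1$ of all mod $\ell$ local systems, uniformly in $\ell\neq p$. Finite generation itself remains open, and we identify what is still needed for it.

## 0 Introduction

We pursue two goals. The first is to show that the wild ramification of local systems on a proper rigid space, although of unbounded depth, has bounded variation. The second is to deduce finiteness theorems for cohomology and for the fundamental group. Throughout, $K$ is a complete algebraically closed extension of $\mathbf Q_p$, and generation of profinite groups is meant topologically.

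### 0.1 Nonabelian finiteness in rigid geometry

Haine, Holzschuh and Wolf [HHW24] showed that the basechange theorems of étale cohomology hold with nonabelian coefficients, by reducing to the abelian case and the case of groupoids. They note that nonabelian finiteness is a separate matter. Its basic form, uniform in the coefficients, is finite generation of the fundamental group. For proper schemes over algebraically closed fields this is a theorem of Grothendieck [SGA1, X, 2.9], and the group is even finitely presented [ESS22; LSS24].

For a smooth proper rigid space, cohomology with finite coefficients is finite [Sch13]. Achinger, Hübner, Lara and Stix record the expectation that the fundamental group is finitely generated, a question they learned from Zavyalov [AHLS26, §1]. They prove it for the *tame* quotient, and identify wild ramification along the special fiber as the obstacle. Our main result concerns the whole group.

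**Theorem 0.1** (finite generation away from $p$; Theorem 4.4). *Let $X$ be a connected proper rigid space over $K$, and let $P\subset\pi_1(X)$ be a Sylow pro-$p$ subgroup. Then $\pi_1(X)$ is generated by $P$ together with finitely many elements.*

This does not follow from the tame case. Passing to the tame quotient kills the *normal closure* of wild inertia, whereas Theorem 0.1 allows a single pro-$p$ subgroup and none of its conjugates.

Properness is essential. If $M$ is a nontrivial irreducible $\mathbf F_\ell[\mathbf Z/p]$-module with $\ell\ne p$, then every $M^k\rtimes\mathbf Z/p$ is a Galois group over the affine line in characteristic $p$ [Ser90]. These groups therefore occur over the closed unit disc, and the conclusion of Theorem 0.1 fails for the disc.

We do not prove that $\pi_1(X)$ is finitely generated. Corollary 4.6 reduces that question to chief factors of order divisible by $p$.

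### 0.2 Bounding ramification

For a projective variety, one proves finite generation by restricting to a projective curve. A proper rigid space may contain no proper curve, so we use affinoid curves.

**Theorem 0.2** (curves with bounded ramification; Corollary 2.9). *Let $X$ be a connected proper rigid space over $K$. There are finitely many connected smooth affinoid curves $S_j$ over a complete algebraically closed extension of $K$, maps $S_j\to X$, and a constant $c$ such that:*

1. *The images of the groups $\pi_1(S_j)$, together with finitely many elements, generate $\pi_1(X)$.*
2. *For every prime $\ell\neq p$ and every $\mathbf F_\ell$-local system $L$ on $X$, the Swan conductors of $L$ at the boundary of $S_j$ and the dimension of $\mathrm H^1(S_j,L)$ are at most $c\cdot\operatorname{rk}L$.*

It is tempting to argue only that $S_j$ extends to a larger curve on which $L$ is defined. This is not enough. The Swan conductor is the slope of a convex function, the *depth*, and Kummer covers of large $p$-power degree show that the ratio of depth to rank is unbounded. So we must bound the *oscillation* of the depth without bounding the depth.

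**Proof Overview.** Using a theorem of Achinger, we cover $X$ by finite étale covers of balls. On such a chart, let $u(x)$ be the largest depth of $L$ along a small disc near $x$.

The main step shows that $u$ is subharmonic along curves (Proposition 2.3). Given a curve $\gamma$ and a small disc $g$, we consider the curve $w\mapsto\gamma(w^q)+g(w)$, where $q$ is a large power of $p$. It travels along $\gamma$, but on small discs the local system only sees $g$. The one-dimensional Grothendieck–Ogg–Shafarevich formula then gives the required inequality.

Since $X$ is compact and has no boundary, a Harnack argument shows that $u$ is within $O(\operatorname{rk}L)$ of its supremum at any fixed point. Generic curves detect $u$, so convexity bounds their Swan conductors.

The one-variable theory that we use is due to Lütkebohmert, Huber and Ramero [Lüt93; Hub01; Ram05]. Our subharmonicity statement is an étale analogue of the results of Kedlaya and Xiao on radii of convergence of $p$-adic differential equations [KX10]. The Harnack argument is modeled on the classical one for plurisubharmonic functions.

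### 0.3 Application: uniform bounds for cohomology

**Theorem 0.3** (Theorem 3.1). *Let $X$ be a connected proper rigid space over $K$. There is a constant $c$ such that*
$$\dim \mathrm H^1(X,L)\le c\cdot\operatorname{rk}L$$
*for every prime $\ell\neq p$ and every $\mathbf F_\ell$-local system $L$ on $X$.*

This controls the abelian chief factors of $\pi_1(X)$ of order prime to $p$. For the nonabelian ones we count twisted torsors on the curves $S_j$, using the theorem of Obus–Wewers and Pop on lifting cyclic covers. Theorem 0.1 then follows from a counting argument in the style of Gaschütz and Lubotzky [Lub02]. This last part depends on the classification of finite simple groups; Theorems 0.2 and 0.3 do not.

### Linear overview

Section 1 collects the facts about covers, curves and charts that we need. Section 2 proves subharmonicity and the Harnack inequality, and deduces Theorem 0.2. Section 3 treats cohomology, and Section 4 treats the fundamental group.

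## 1 Background

We fix conventions in §1.1, review ramification on curves in §1.2, and choose charts in §1.3.

### 1.1 Notation and terminology

**Notation 1.1.** We work with Berkovich spaces. A *field* is a complete algebraically closed extension of $K$. All radii lie in $|K^\times|$, and we use the same letter for a radius and a scalar of that absolute value. We write $\mathbb D(t)$ for the closed disc and $\mathbb B(t)$ for the closed $d$-dimensional polydisc of radius $t$, which we call a ball. Put $\mathbb D=\mathbb D(1)$ and $\mathbb B=\mathbb B(1)$.

A *local system* $L$ is a locally constant sheaf of finite-dimensional $\mathbf F_\ell$-vector spaces, for some $\ell\neq p$. Its rank is always denoted by $r$. The constant in $O(r)$ may depend on $X$ and on choices made independently of $L$, but never on $\ell$ or $L$.

**Recollection 1.2** (descent). Let $Z\to X$ be a surjection of compact separated rigid spaces, with $X$ connected. Then $\pi_1(X)$ is generated by the images of the fundamental groups of the components of $Z$, together with finitely many elements. Indeed, open and closed subsets of finite étale covers descend along surjections of compact Hausdorff spaces, so the argument of [SGA1, IX, §5] applies.

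Connectedness is preserved by extension of fields. Thus $\pi_1(X_{K'})\to\pi_1(X)$ is surjective for every field $K'$.

**Recollection 1.3** (Krasner's lemma). Let $Y\to\mathbb B(R)$ be finite étale. There is an $\varepsilon>0$ such that any two maps $g,g'\colon T\to\mathbb B(R)$, over any field, with $\|g-g'\|\le\varepsilon$ have isomorphic pullbacks of $Y$. The isomorphism is natural in $T$ and is the identity when $g=g'$. To obtain it, extend the identity from the diagonal of $\mathbb B(R)\times\mathbb B(R)$ to a neighborhood. In particular, $Y$ splits over every ball of radius $\varepsilon$.

### 1.2 Ramification on curves

**Recollection 1.4** (depth and Swan conductors [Hub01; Ram05]). Let $L$ be a local system on a smooth curve $S$ over a field. Each point $y$ of type 2 or 3 has a *depth* $\delta(y)\geq0$, also called the discriminant function. It vanishes where $L$ is constant and is unchanged by extension of fields. It is continuous and piecewise affine on segments, for the metric given by the logarithm of the radius. Its outgoing slope along a branch $\beta$ is the Swan conductor $\operatorname{sw}_\beta(L)$.

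If $V$ is a connected affinoid domain in the interior of $S$, then $\mathrm H^i(V,L)=0$ for $i\geq2$, and
$$\chi(V,L)=r\,\chi(V)-\sum_\beta\operatorname{sw}_\beta(L).\tag{1.1}$$
Here $\beta$ runs over the branches leaving $V$, and $\chi(V)=\chi(V,\mathbf F_\ell)$.

Let $y$ be a point of type 2. After extending the field, choose a rational point $\tilde y$ over $y$. It lies in an open unit disc $D_y$ whose boundary is the canonical lift of $y$. We write $D_y(t)$ for the closed subdisc of radius $t$ about $\tilde y$. By the depth of a closed disc we mean the depth at its Gauss point.

**Lemma 1.5.** *In this situation:*

1. *If $\chi(V)\le0$, then $\sum_\beta\operatorname{sw}_\beta(L)\geq r\chi(V)$. In particular, $\delta$ is convex along annuli.*
2. *If $V$ is a disc, its Swan conductor is nonnegative. Thus depth is nondecreasing along nested discs.*
3. *For $t<1$ we have $\delta(y)-r\log(1/t)\le\delta(D_y(t))\le\delta(y)$.*

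*Proof.* If $L$ has no nonzero section on $V$, then $\chi(V,L)\le0$. Otherwise $L$ contains the constant sheaf. By induction on $r$, we get $\chi(V,L)\le0$ whenever $\chi(V)\le0$. For a disc we have $\chi(V,L)\le r$. Now (1) and (2) follow from (1.1).

For (3), choose a Galois cover trivializing $L$. By simultaneous semistable reduction, over all but finitely many residue discs at $y$ it is a disjoint union of discs whose stabilizers are $p$-groups. The exceptional discs are defined over the original field, so $D_y$ is not one of them. The same description holds over $D_y(t)$. Hence $\mathrm H^1(D_y(t),L)=0$, and the slope of $\delta$ along $D_y$ lies between $0$ and $r$. ∎

**Notation 1.6.** A *disc* in $X$ is a map $\varphi\colon\mathbb D\to X$ over some field. Write $\delta(\varphi)$ for the depth of $\varphi^*L$ on $\mathbb D$, and put $\varphi^{(t)}(w)=\varphi(tw)$. To *recenter* $\varphi$ is to replace it by $\varphi(w_0+w)$, where $w_0$ is a unit whose reduction is transcendental over the residue field of the field of definition. This does not change $\delta(\varphi)$. By Lemma 1.5, a recentered disc satisfies
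$$\delta(\varphi^{(t)})\geq\delta(\varphi)-r\log(1/t).\tag{1.2}$$

**Recollection 1.7** (skeleta and harmonic functions [Thu05]). Let $S$ be a connected smooth affinoid curve with finitely many marked points of type 2. There is a smallest connected finite subgraph $\Gamma$ containing the boundary and the marked points whose complement is a disjoint union of open discs. At an interior point of genus $g$ and valence $n$, the fiber of the retraction to $\Gamma$ has Euler characteristic $2-2g-n$. This is at most $0$ unless the point is marked.

A function is *harmonic* if it factors through the retraction, is piecewise affine, and has outgoing slopes summing to zero at interior points. Harmonic functions with given boundary values exist and are unique. They pull back to harmonic functions along finite maps. The value at $y$ is a weighted average of the boundary values. The weight of a boundary point is positive if it can be joined to $y$ by a path avoiding the other boundary points.

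**Recollection 1.8** (norms of differentials [CTT16, §4]). Let $w$ be an étale function on a smooth curve, and put $\lambda(y)=-\log\|dw\|_y$. If $w$ maps $D_y(t)$ isomorphically onto a disc of radius $\eta$, then $\lambda(y)=\log(t/\eta)$. At an interior point of genus $g$ and valence $n$ of a skeleton, the slopes of $\lambda$ along the skeleton sum to $2g-2+n$. This is the degree formula for the reduction of $dw$.

### 1.3 Charts

Until Corollary 2.9, let $X$ be connected, smooth and proper of dimension $d\geq2$.

**Recollection 1.9** ([Ach17, Proposition 6.6.1]; [Zav25, Appendix D]). An affinoid over $K$ that admits an étale map to $\mathbb B$ admits a finite étale map to $\mathbb B$.

**Construction 1.10** (tiles). Each point $x\in X$ has a strictly affinoid neighborhood $U$ with a finite étale map $f$ to a ball. Since $X$ has no boundary and $f$ is finite, $f(x)$ is an interior point of the ball. It therefore lies in an open ball of smaller radius. After translating, rescaling and using compactness, we obtain $R>1$ and finitely many finite étale *charts*
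$$f_\alpha\colon U_\alpha\to\mathbb B(R)$$
such that the sets $f_\alpha^{-1}(\mathbb B)$ cover $X$. The preimage of the open ball of radius $R$ is open in $X$.

A *tile* is a connected component $V$ of some $f_\alpha^{-1}(\mathbb B)$, together with its chart. Write $\partial V$ for the finite set of points of $V$ over the Gauss point of $\mathbb B$.

Fix $\varepsilon<1$ satisfying Recollection 1.3 for every chart. For a point $x$ of $U_\alpha$ with values in a field, let $U_{\alpha,x}$ be the sheet through $x$ over the ball of radius $\varepsilon$ about $f_\alpha(x)$. Shrinking $\varepsilon$, we arrange the following: whenever a tile $V\subset U_\alpha$ meets a tile $V'$, there is a point $x_{V,V'}\in V(K)$ with $U_{\alpha,x_{V,V'}}\subset V'$. We omit $\alpha$ when the chart is understood.

## 2 From subharmonicity to bounded Swan conductors

Here we prove Theorem 0.2. In §2.1 we define the depth function of a chart, and in §2.2 we prove that it is subharmonic. In §2.3 we construct generic curves and compare them with this function. We combine these results in §2.4.

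### 2.1 The depth function of a chart

**Definition 2.1.** Let $L$ be a local system on $X$. For a point $x$ of a chart $U$ with values in a field, put
$$u(x)=\sup\{\delta(\varphi)\mid \varphi \text{ is a disc in }U_x\},$$
where we allow arbitrary extensions of the field.

By Krasner's lemma, $L$ is constant on all sufficiently small balls, so (1.2) shows that $u$ is bounded. It is constant on $U_x$ and depends only on the image of $x$ in the Berkovich space $U$. For a tile $V$, put $A_V=\sup_Vu$, and put $A=\max_VA_V$.

**Lemma 2.2** (change of chart). *For every chart $U_\alpha$ and $x\in U_\alpha$, we have $u(x)\le A+O(r)$. If $U_{\alpha,x}$ is contained in a tile $V'$, then $u(x)\le A_{V'}+O(r)$.*

*Proof.* Let $V'$ be a tile in the chart $U_\beta$. For $x'\in U_\alpha\cap V'$ and $\|v\|\le\varepsilon$, let $x'+v$ denote the point of $U_{\alpha,x'}$ over $f_\alpha(x')+v$. The conditions
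$$x'+v\in U_\beta,\qquad \|f_\beta(x'+v)-f_\beta(x')\|<\varepsilon$$
hold on a neighborhood of the compact set $v=0$. So they hold for all $\|v\|\le\eta$, with $\eta$ independent of $x'$. By connectedness, these points $x'+v$ lie in $U_{\beta,x'}$. Choose one $\eta<1$ that works for all $\alpha$ and $V'$.

Now let $\varphi$ be a recentered disc in $U_{\alpha,x}$, and let $V'$ be a tile containing $x'=\varphi(0)$. Then $\varphi^{(\eta)}$ lies in $U_{\beta,x'}$. By (1.2), we get $\delta(\varphi)\le A_{V'}+r\log(1/\eta)$. Both claims follow. ∎

### 2.2 Subharmonicity

**Proposition 2.3** (subharmonicity of the depth). *Let $f\colon U\to\mathbb B(R)$ be a chart. Let $\Omega$ be a connected affinoid domain in the affine line over a field, let $\gamma\colon\Omega\to\mathbb B(R)$ be a map, and put $S=\Omega\times_{\mathbb B(R)}U$. If $h$ is harmonic on $S$ and $u\le h$ on $\partial S$, then $u\le h$ on $S$.*

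*Proof.* Let $y\in S$. After extending the field and changing the coordinate, we may assume that $\Omega\subset\mathbb D$ and that $y$ is a rational point over $0$. Let $\varphi$ be a recentered disc in $U_y$, and put $g=f\circ\varphi-f(y)$, so that $\|g\|\le\varepsilon$. We show that for every $\eta<1$,
$$\delta(\varphi^{(\eta)})\le h(y)+r\log(1/\eta).\tag{2.1}$$
By (1.2), letting $\eta\to1$ then gives $\delta(\varphi)\le h(y)$, as required.

*The auxiliary curve.* Let $q$ be a power of $p$. Put
$$\Omega_q=\{w\in\mathbb D\mid w^q\in\Omega\},\qquad \Psi(w)=\gamma(w^q)+g(w).$$
Let $S_q\to\Omega_q$ be the pullback of $U$ along $\Psi$, and give $S_q$ the pullback of $L$. Since $\|g\|\le\varepsilon$, Krasner's lemma identifies $S_q$ with $\Omega_q\times_\Omega S$. A point of $S_q$ over $x\in S$ maps into $U_x$. We pull $h$ back to a harmonic function on $S_q$.

Fix $\eta<\eta_1<1$. As $q\to\infty$, the quantity $|w'^q-w^q|$ tends to $0$ uniformly for $w,w'\in\mathbb D$ with $|w'-w|\le\eta_1$. So for large $q$ the following hold.

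- The domain $\Omega_q$ contains the disc of radius $\eta_1$ about each of its points, over any field. In particular, its boundary points have radius greater than $\eta$.
- On each disc of radius $\eta$ in $\Omega_q$, the map $\Psi$ varies by at most $\varepsilon$. So $S_q$ splits over that disc.
- On $\mathbb D(\eta)$, the map $\Psi$ is as close to $f\circ\varphi$ as we wish.

Let $y_\eta$ be the Gauss point of the sheet over $\mathbb D(\eta)$ that lies over $y$. By Krasner's lemma for a cover trivializing $L$, for large $q$ we have
$$\delta(y_\eta)=\delta(\varphi^{(\eta)}).$$
Also $h(y_\eta)=h(y)$, because harmonic functions are constant on discs.

*The boundary values.* Put $\lambda=-\log\|dw\|$ on $S_q$. Let $b\in\partial S_q$, with image $b_0\in\partial S$. The sheet through $\tilde b$ over the disc of radius $\eta$ is $D_b(t)$ for some $t<1$. It maps into $U_x$ for a point $x$ over $b_0$. Hence
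$$\delta(D_b(t))\le u(b_0)\le h(b).$$
Lemma 1.5(3) and Recollection 1.8 give
$$\delta(b)+r\lambda(b)\le h(b)+r\log(1/t)+r\log(t/\eta)=h(b)+r\log(1/\eta).\tag{2.2}$$

*The maximum principle.* Let $\Gamma$ be the skeleton of the component of $S_q$ containing $y_\eta$, with $y_\eta$ marked. Consider the functions
$$G=-\log\max(|w|,\eta),\qquad F=\delta+r\lambda-h-rG.$$
The function $G$ is nonnegative and superharmonic. It does not decrease on entering a disc, so its slopes along $\Gamma$ have nonpositive sum at each interior point.

At an interior point other than $y_\eta$, of genus $g'$ and valence $n$, the slopes of $\delta$ sum to at least $-r(2g'-2+n)$ by Lemma 1.5(1). Those of $\lambda$ sum to $2g'-2+n$. At the leaf $y_\eta$, the slope of $\delta$ is nonnegative, and $\lambda$ and $G$ both have slope $-1$. Thus the slopes of $F$ have nonnegative sum at every interior point of $\Gamma$, and $F$ attains its maximum on the boundary.

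By (2.2), this maximum is at most $r\log(1/\eta)$. Since $\lambda(y_\eta)=G(y_\eta)$, we have $F(y_\eta)=\delta(\varphi^{(\eta)})-h(y)$. This proves (2.1). ∎

### 2.3 Generic curves

**Construction 2.4.** Fix $\theta<1$ and put $\theta_k=\min(1,\theta^{k-2})$. Thus $\theta_1=\theta_2=1$, and $\theta_k$ decreases strictly to $0$ for $k\geq2$. Fix $t_0>1$ with $t_0^2\le R$ and $\theta t_0<1$.

For $a\in\mathbb B(K')$, the *generic curve through $a$* is
$$\Phi_a(w)=a+\sum_{k\geq1}\theta_kc_kw^k.$$
Here the $c_k$ are integral vectors over an extension of $K'$, and the reductions of all their coordinates are algebraically independent over the residue field of $K'$. The series maps $\mathbb D(t_0)$ to $\mathbb B(R)$. It maps $\mathbb D$ to $\mathbb B$, taking Gauss point to Gauss point.

**Lemma 2.5** (Bertini). *If $Y\to\mathbb B$ is a connected finite étale cover over $K'$, then its pullback along $\Phi_a\colon\mathbb D\to\mathbb B$ is connected.*

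*Proof.* By Krasner's lemma, we may truncate $\Phi_a$ in some degree $n\geq2$. Its coefficients then define the Gauss point $\xi$ of a unit polydisc $\mathcal P$ with coordinates $c_1,\dots,c_n$.

Suppose that the pullback is disconnected. Its fiber over $w=0$ consists of $K'$-points, so every component over $\mathcal H(\xi)$ has a rational point and is geometrically connected. Thus there is a nontrivial idempotent over $\mathcal H(\xi)$. It spreads out to an idempotent $e$ on the pullback to $\mathbb D\times\mathcal P^\circ$, where $\mathcal P^\circ$ is the tube of a dense open subset of the reduction of $\mathcal P$.

Put $T=\{|w|=1\}\times\mathcal P^\circ$, and let $\Phi\colon T\to\mathbb B$ be the evaluation map. Every component of a finite étale cover of $\mathbb D$ surjects onto $\mathbb D$, so $e$ remains nontrivial over $T$. Using $\Phi$ as a coordinate in place of $c_1$, we see that $T$ is the tube of an open subset in a product of $\mathbb B$ with a torus and a polydisc. So the image $\mathbb B^\circ$ of $\Phi$ is the tube of an open subset of affine space, and the fibers of $\Phi$ are geometrically connected. Therefore $e$ descends to $Y|_{\mathbb B^\circ}$.

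We claim that this open subset contains all points of codimension one. Let $\Delta$ be an irreducible divisor, with equation $H=0$. The preimage of $\Delta$ under
$$(w,c)\mapsto\bar a+c_1w+c_2w^2,\qquad w\neq0,$$
is irreducible and dominates $\Delta$. For generic $c$, the polynomial $H(\bar a+c_1w+c_2w^2)$ has degree $2\deg H$ and vanishes to order at most $\deg H$ at $0$. It therefore has a nonzero root. So the preimage of $\Delta$ also dominates the parameter space, and meets the reduction of $T$. This proves the claim.

By Hartogs' theorem, $\mathcal O(\mathbb B^\circ)=\mathcal O(\mathbb B)$. Since $\mathcal O(Y)$ is a finite projective $\mathcal O(\mathbb B)$-module, $e$ extends to a nontrivial idempotent on $Y$. This is a contradiction. ∎

Let $V$ be a tile and $b\in\partial V$. A *generic disc of radius $\eta\le\varepsilon$ at $b$* is a disc $\varphi$ in $V$ with the following properties. The point $\varphi(0)$ lies over $b$. Writing $f\circ\varphi=\sum a_kw^k$, the vectors $a_k/(\theta_k\eta^k)$ for $k\geq1$ are integral, and their coordinates have algebraically independent reductions over the residue field of $\mathcal H(b)$.

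The coefficients of such a disc induce the Gauss norm on a polynomial ring over $\mathcal H(b)$. Hence any two such discs agree over a common field, and they have the same depth. Write $\delta_{\mathrm{gen}}(b)$ for this depth when $\eta=\varepsilon^2$.

**Lemma 2.6** (generic discs detect the depth). *For $b\in\partial V$, we have $u(b)\le\delta_{\mathrm{gen}}(b)+O(r)$.*

*Proof.* Let $x$ lie over $b$. Every point of $U_x$ also lies over $b$, since $U_x$ is connected and maps to the Gauss point of $\mathbb B$.

Start with any disc in $U_x$. Recenter it and shrink it by the factor $\theta\varepsilon$, and call the result $\varphi$. The coefficient of $w^k$ in $g=f\circ\varphi$ has norm at most $\theta_k\varepsilon^k$ for $k\geq1$. By (1.2), it suffices to bound $\delta(\varphi^{(\varepsilon)})$.

Put $\Theta(w)=\sum_{k\geq1}\theta_k\varepsilon^kc_kw^k$, with the $c_k$ generic over the field of definition of $\varphi$. For a power $q$ of $p$, let $\psi$ be the disc in $U_x$ lifting $g+w^q\Theta$. For large $q$, Krasner's lemma and Lemma 1.5(2) give
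$$\delta(\varphi^{(\varepsilon)})=\delta(\psi^{(\varepsilon)})\le\delta(\psi).$$

Now recenter $\psi$ at $w_0$ and shrink it by $\varepsilon$. For large $q$, the result has the same depth as the lift of
$$(g+w_0^q\Theta)(w_0+\varepsilon w).$$
Divide the coefficient of $w^k$ in this series by $\theta_k\varepsilon^{2k}$. Its reduction is $\bar w_0^{\,q}\bar c_k$ plus a term depending only on $g$ and $w_0$. So the lift is a generic disc of radius $\varepsilon^2$ at $b$. By (1.2), we get $\delta(\psi)\le\delta_{\mathrm{gen}}(b)+r\log(1/\varepsilon)$. ∎

### 2.4 The Harnack inequality

**Proposition 2.7** (Harnack inequality). *Let $V$ be a tile, and fix a point $x$ of $V$ with values in a field. Then $u(x)\geq A-O(r)$.*

*Proof.* First we show that $A_V=\max_{\partial V}u$. For any point $x'$ of $V$, apply Proposition 2.3 to $\Phi_{f(x')}\colon\mathbb D\to\mathbb B$, with a locally constant function $h$. The boundary of the pullback of $V$ maps to $\partial V$, so $u(x')\le\max_{\partial V}u$.

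Next we show that there is a constant $C$, independent of $L$, such that
$$A-u(x)\le C(A-A_V)+O(r).\tag{2.3}$$
Let $\gamma=\Phi_{f(x)}$. Choose $s<1$ such that $\gamma$ varies by at most $\varepsilon$ on $\mathbb D(s)$. Let $\Omega$ be the annulus $s\le|w|\le t_0$, and put $S=\Omega\times_{\mathbb B(R)}U$. The Gauss point $x_s$ of the sheet through $x$ over $\mathbb D(s)$ is a boundary point of $S$, and $u(x_s)=u(x)$.

For each $b\in\partial V$, choose a point $y_b\in S$ over $b$ and over the Gauss point of $\mathbb D$. It is an interior point of $S$. By Lemma 2.5, the pullback of $V$ to $\mathbb D$ is connected. Hence $y_b$ can be joined to $x_s$ by a path avoiding the other boundary points of $S$. So $x_s$ has positive weight $\omega_b$ in the harmonic average at $y_b$. These weights do not depend on $L$.

Choose $b$ with $u(b)=A_V$. Proposition 2.3 and Lemma 2.2 give
$$A_V\le\omega_b\,u(x)+(1-\omega_b)\bigl(A+O(r)\bigr).$$
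This proves (2.3).

Finally, suppose that $V$ meets a tile $V'$. Apply (2.3) to $x_{V,V'}$. By Lemma 2.2, we have $u(x_{V,V'})\le A_{V'}+O(r)$, so
$$A-A_{V'}\le C(A-A_V)+O(r).$$
Some tile has $A_V=A$. Since $X$ is connected and there are finitely many tiles, $A-A_V=O(r)$ for every $V$. Now (2.3) gives the claim. ∎

**Theorem 2.8** (bounded Swan conductors). *Let $a$ be a point over the Gauss point of $\mathbb B$. For a tile $V$, let $S_V$ be the pullback of $V$ along $\Phi_a\colon\mathbb D\to\mathbb B$. Then $S_V$ is connected and $\pi_1(S_V)\to\pi_1(V)$ is surjective. The Swan conductors of $L$ at the branches leaving $S_V$, and the dimension of $\mathrm H^1(S_V,L)$, are at most $O(r)$.*

*Proof.* The first assertion follows from Lemma 2.5, applied to $V$ and to its connected finite étale covers.

Let $b'\in\partial S_V$ lie over $b\in\partial V$, and let $w_0$ be the coordinate of a rational point over $b'$. Consider the series $\Phi_a(w_0+\varepsilon^2w)$. After normalization, its coefficients reduce to
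$$\bar a+\bar c_1\bar w_0+\bar c_2\bar w_0^2,\qquad \bar c_1+2\bar c_2\bar w_0,\qquad \bar c_2,\qquad \bar c_3,\ \dots$$
These are algebraically independent over the residue field of $K$. So the corresponding subdisc of $D_{b'}$ is a generic disc of radius $\varepsilon^2$ at $b$. Lemma 1.5(3), Lemma 2.6 and Proposition 2.7 give
$$\delta(b')\geq\delta_{\mathrm{gen}}(b)\geq A-O(r).$$

The curve $S_V$ lies in the interior of the pullback of $U$ to $\mathbb D(t_0)$. For each branch $\beta$ leaving $S_V$ at $b'$, fix an open annulus representing $\beta$ and a point $y$ of type 2 on its skeleton. For some fixed $t$, the disc $D_y(t)$ maps into $U_{\tilde y}$. By Lemmas 1.5(3) and 2.2,
$$\delta(y)\le A+O(r).$$
Convexity along the annulus now gives
$$\operatorname{sw}_\beta(L)\le\frac{\delta(y)-\delta(b')}{\operatorname{dist}(b',y)}\le O(r).$$
The bound on $\mathrm H^1$ follows from (1.1) and $\dim\mathrm H^0\le r$. ∎

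We now drop the assumptions of smoothness and dimension.

**Corollary 2.9.** *Theorem 0.2 holds for every connected proper rigid space $X$ over $K$.*

*Proof.* Choose a resolution of singularities of $X_{\mathrm{red}}$ [Tem12, Theorem 5.2.2]. By Recollection 1.2, it suffices to treat its components. Those of dimension at most one are algebraic, so their fundamental groups are finitely generated. For the others, take the curves $S_V$ of Theorem 2.8, and apply Recollection 1.2 to the cover by tiles. ∎

## 3 Application: uniform bounds for cohomology

In this section and the next, $X$ is any connected proper rigid space over $K$. We fix curves $S_j$ as in Corollary 2.9. For a finite group $N$ with an action of a profinite group $H$, we write $\mathrm Z^1(H,N)$ for the set of continuous cocycles. A cocycle is determined by its values on a generating set.

**Theorem 3.1.** *For all local systems $L$ on $X$, we have $\dim\mathrm H^1(X,L)=O(r)$.*

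*Proof.* Let $N$ be the stalk of $L$. Suppose that $\pi_1(X)$ is generated by the images of the $\pi_1(S_j)$ and $n$ further elements. Then
$$\dim\mathrm Z^1(\pi_1(X),N)\le nr+\sum_j\bigl(r+\dim\mathrm H^1(S_j,L)\bigr)=O(r).\qquad∎$$

**Corollary 3.2** (linear growth). *There is a constant $c$ such that for every finite étale cover $X'\to X$ of degree $m$ and every $\ell\ne p$,*
$$\dim\mathrm H^1(X',\mathbf F_\ell)\le cm\qquad\text{and}\qquad\sum_j\dim\mathrm H^1(S_j\times_XX',\mathbf F_\ell)\le cm.$$

*Proof.* Apply Theorem 3.1 and Corollary 2.9 to the pushforward of the constant sheaf. ∎

**Observation 3.3.** If $X'$ is connected, then $\pi_1(X')$ is generated by $O(m)$ elements together with the images of the fundamental groups of the components of the curves $S_j\times_XX'$. This follows from part (1) of Theorem 0.2 by the Reidemeister–Schreier argument. There are $O(m)$ such components.

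## 4 Application: generating the fundamental group

We now prove Theorem 0.1. The task is to count complements to chief factors of order prime to $p$. A simple group of order prime to $p$ may have automorphisms of order $p$, so we first count torsors twisted by a wild cyclic cover (§4.1). We count complements in §4.2 and conclude in §4.3.

### 4.1 Twisted torsors on affinoid curves

In this subsection $p$ is odd, and $b_1$ denotes the dimension of $\mathrm H^1(-,\mathbf F_2)$. We use two known results.

- A cyclic Galois cover of smooth projective curves over an algebraically closed field $k$ of characteristic $p$ lifts to a finite extension of the Witt vectors of $k$ [OW14; Pop14].
- Let $v$ be a vertex of the skeleton of a smooth affinoid curve. Let $C_v^\circ$ be the residue curve at $v$, punctured at the edges and at the branches leaving the affinoid. Torsors under a group of order prime to $p$ on the open star of $v$, including its residue discs, are equivalent to torsors on $C_v^\circ$. See [Ber93, §6.3] and [Saï97].

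**Proposition 4.1.** *Let $W_1\to W$ be a Galois cover of connected smooth affinoid curves over a field, with cyclic group $E$ of $p$-power order $e$. Let $E$ act on a nontrivial finite group $Q$ of order prime to $p$. Suppose that $\kappa\geq1$ satisfies $|Q^{E'}|\le|Q|^{\kappa/|E'|}$ for every subgroup $E'\subset E$. Then*
$$\log_{|Q|}|\mathrm Z^1(\pi_1(W),Q)|\le200\,\kappa\Bigl(1+b_1(W)+\frac{b_1(W_1)}e\Bigr).$$

*Proof.* Each cohomology class contains at most $|Q|$ cocycles, and the classes correspond to $E$-equivariant $Q$-torsors on $W_1$. We count these torsors.

Give the skeleton of $W_1$ its minimal vertex set. Since $p$ is odd, $E$ reverses no edge. Write $\chi_v=\chi(C_v^\circ)$, so that $\sum_v\chi_v=\chi(W_1)$. Call $v$ *hyperbolic* if $\chi_v<0$. Any other vertex is a boundary point with $C_v^\circ$ equal to $\mathbf A^1$ or $\mathbf G_m$, and has valence at most one. The case $\mathbf A^1$ occurs only if $W_1$ is a disc. Hence
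$$\sum_{v\text{ hyperbolic}}|\chi_v|\le b_1(W_1).\tag{4.1}$$
The nonhyperbolic vertices form at most $1+b_1(W)$ orbits, as this bounds the number of boundary points of $W$.

An equivariant torsor is determined by its restrictions to the stars of the vertices and by gluing isomorphisms along the edges. It suffices to consider one vertex or edge in each orbit. We repeatedly use that a $p$-group acting on a set of cardinality prime to $p$ has a fixed point.

*Hyperbolic vertices.* Let $E_v$ be the stabilizer of $v$. Let $I_v\subset E_v$ be the subgroup acting trivially on $C_v^\circ$, and put $\bar E=E_v/I_v$. In an $E_v$-equivariant $Q$-torsor on $C_v^\circ$, the fixed locus of $I_v$ is an $\bar E$-equivariant $Q^{I_v}$-torsor. It determines the original torsor.

Lift the smooth compactification of $C_v^\circ$, with its $\bar E$-action, to characteristic zero. The punctures lift equivariantly. Indeed, if $\sigma$ generates a nontrivial stabilizer and $z$ is a local parameter, Weierstrass preparation gives a zero of $\sigma(z)-z$ in the residue disc. By specialization for prime-to-$p$ covers [SGA1, XIII], the equivariant torsors are the same on the lifted curve.

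The quotient of the lifted curve by $\bar E$ is a hyperbolic orbifold of Euler characteristic $-\mu$, where $\mu=|\chi_v|/|\bar E|$. Hurwitz's bound gives $\mu\geq1/42$. The orbifold fundamental group is generated by at most $2(\mu+2)\le170\mu$ elements. So the number of equivariant torsors at $v$ is at most
$$|Q^{I_v}|^{170\mu}\le|Q|^{170\kappa|\chi_v|/|E_v|}.$$
The orbit of $v$ has $e/|E_v|$ elements. By (4.1), the hyperbolic vertices contribute at most $170\kappa\, b_1(W_1)/e$ to the exponent of $|Q|$.

*Other vertices.* Here the prime-to-$p$ fundamental group of $C_v^\circ$ is procyclic and $E_v$ is cyclic. So there are at most $|Q|^2$ equivariant torsors for each orbit.

*Edges.* The stabilizer $E'$ of an edge acts trivially on the residue curve at an interior point of type 2 of that edge. Restricting to a geometric point of this curve shows that there are at most $|Q^{E'}|\le|Q|^{\kappa/|E'|}$ equivariant gluing isomorphisms.

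A hyperbolic vertex has valence at most $3|\chi_v|$. By (4.1), the edges that meet hyperbolic vertices contribute at most $3\kappa\, b_1(W_1)/e$ to the exponent. The remaining edges contribute at most $1+b_1(W)$. Adding all the contributions proves the claim. ∎

### 4.2 Complements to chief factors

**Recollection 4.2** (coprime automorphisms). Let $T$ be a nonabelian finite simple group of order prime to $p$. Then $p$ is odd, by the Feit–Thompson theorem. There is a decomposition
$$\operatorname{Aut}(T)=Q\rtimes E,$$
where $Q$ has order prime to $p$ and $E$ is a cyclic $p$-group. We have $|Q|\le|T|^2$, since $T$ is generated by two elements. There is an absolute constant $\kappa$ such that $|Q^{E'}|\le|Q|^{\kappa/|E'|}$ for all $E'\subset E$.

These facts follow from the classification; see [GLS98, §§2.5, 4.9 and 7.1]. If $E\neq1$, then $T$ is of Lie type over some $\mathbf F_q$, and $E$ consists of field automorphisms. The fixed points of $E'$ in the inner-diagonal group form the corresponding group over $\mathbf F_{q^{1/|E'|}}$. The index of the inner-diagonal group in $Q$ is bounded by an absolute power of $q^{1/|E|}$. The last inequality now follows from the order formulas.

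**Proposition 4.3.** *There is a constant $c$ with the following property. If $G$ is a finite quotient of $\pi_1(X)$ and $N\subset G$ is a minimal normal subgroup of order prime to $p$, then $N$ has at most $|N|^c$ complements in $G$.*

*Proof.* We may assume that a complement exists. Through it, $G/N$, and hence $\pi_1(X)$, acts on $N$. The number of complements is at most $|\mathrm Z^1(\pi_1(X),N)|$. If $N$ is abelian, the claim follows from Theorem 3.1.

Otherwise $N=T^m$ with $T$ nonabelian simple, and $\pi_1(X)$ permutes the factors transitively. Let $H$ be the stabilizer of one factor, and let $X'\to X$ be the corresponding cover of degree $m$. By the nonabelian Shapiro lemma,
$$|\mathrm Z^1(\pi_1(X),N)|\le|N|\cdot|\mathrm Z^1(H,T)|.$$

Write $\operatorname{Aut}(T)=Q\rtimes E$ as in Recollection 4.2, and put $e=|E|$. Twisting the action $H\to\operatorname{Aut}(T)$ by a cocycle gives a homomorphism with the same composite $\alpha\colon H\to E$. Since $T$ has trivial center, this homomorphism determines the cocycle. Thus $\mathrm Z^1(H,T)$ injects into $\mathrm Z^1(H,Q)$, where $H$ acts on $Q$ through $\alpha$.

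Let $X_1\to X'$ be the $E$-torsor defined by $\alpha$. Let $W$ run over the components of the curves $S_j\times_XX'$. Apply Proposition 4.1 to a component of $W\times_{X'}X_1$. The ratio of $b_1$ to the degree is the same for this component as for the whole torsor. Together with Observation 3.3, this gives
$$\log_{|Q|}|\mathrm Z^1(H,Q)|\le O(m)+200\kappa\sum_W\Bigl(1+b_1(W)+\frac{b_1(W\times_{X'}X_1)}e\Bigr).$$
Corollary 3.2, applied to $X'$ and to $X_1$, bounds the right-hand side by $O(m)$. Since $|Q|^m\le|N|^2$, the claim follows. ∎

### 4.3 Generation

We use Pyber's theorem [Lub02, Theorem 1.3]: there is an absolute constant $c_0$ such that a finite group has at most $t^{c_0}$ core-free maximal subgroups of index $t$.

**Theorem 4.4** (finite generation away from $p$). *For every Sylow pro-$p$ subgroup $P\subset\pi_1(X)$, the group $\pi_1(X)$ is generated by $P$ and finitely many elements.*

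*Proof.* Let $c$ be as in Proposition 4.3, and fix an integer $n\geq\max(c+2,c_0+3)$. By compactness, it suffices to show that every finite quotient $G$ is generated by the image $P_G$ of $P$ and $n$ elements. We use induction on $|G|$.

Let $N$ be a minimal normal subgroup of $G$. Choose $g_1,\dots,g_n$ that generate $G$ modulo $N$ together with $P_G$. Choose $x_1,\dots,x_n\in N$ uniformly at random.

If $P_G$ and the elements $g_ix_i$ do not generate $G$, they lie in a maximal subgroup $M$ with $MN=G$ and $P_G\subset M$. For a given such $M$, the probability that it contains all the $g_ix_i$ is $[G:M]^{-n}$. There are two kinds of $M$.

First suppose that $M\cap N=1$. Then $|N|=[G:M]$ is prime to $p$, because $M$ contains a Sylow $p$-subgroup. By Proposition 4.3, these subgroups contribute probability at most $|N|^{c-n}\le1/4$.

Now suppose that $M\cap N\ne1$, and let $Z$ be the centralizer of $N$. If $Z\not\subset M$, then $G=MZ$ normalizes $M\cap N$, which contradicts the minimality of $N$. So $Z\subset M$. The core of $M$ meets $N$ trivially, so it lies in $Z$. Thus $M/Z$ is a core-free maximal subgroup of $G/Z$. By Pyber's theorem, these subgroups contribute probability at most
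$$\sum_{t\geq2}t^{c_0-n}<1/4.$$

The total probability of failure is less than $1$, so some choice of the $x_i$ works. ∎

**Corollary 4.5.** *A quotient of $\pi_1(X)$ is finitely generated if its Sylow pro-$p$ subgroups are.*

*Proof.* Take the image of the generating set in Theorem 4.4. ∎

We end by stating precisely what separates Theorem 4.4 from finite generation.

**Corollary 4.6.** *The following are equivalent:*

1. *The group $\pi_1(X)$ is finitely generated.*
2. *There is a constant $c'$ such that, in every finite quotient of $\pi_1(X)$, every minimal normal subgroup $N$ of order divisible by $p$ has at most $|N|^{c'}$ complements.*

*Proof.* If $\pi_1(X)$ has $n$ generators, then each $N$ has at most $|N|^n$ complements. Conversely, given (2) and Proposition 4.3, the proof of Theorem 4.4 works with the trivial subgroup in place of $P$. ∎

**Remark 4.7.** Our method does not prove condition (2). For abelian $N$, it asks for a version of Theorem 3.1 with $\ell=p$. Affinoid curves have infinite first cohomology with $\mathbf F_p$-coefficients, so a bound on Swan conductors is not sufficient for this.
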